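\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\LL}{\mathcal L}
\newcommand{\mc}{\mathcal}
\newcommand{\sT}{\mathsf T}
\newcommand{\sM}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vis}{vis}

\begin{document}
\title[Products of exactly $k\ge 3$ primes]{Products of exactly $k\ge 3$ primes in arithmetic progressions of optimal length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $k\ge 3$. We prove that for almost all $(a,x)\in(\ZZ/q\ZZ)^\times\times[X,2X]$, the interval $(x,x+L]$ contains a product of exactly $k$ primes congruent to $a$ modulo $q$, as soon as $\frac{L(\log\log X)^{k-1}}{\varphi(q)\log X}\to\infty$. This range is best possible. In particular, almost all intervals of length $\psi(x)\log x/(\log\log x)^2$ contain a product of exactly three primes, however slowly $\psi$ tends to infinity. For $q>1$ we quote the recent zero-free half-plane for Dirichlet $L$-functions; the case $q=1$ does not need it.
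\end{abstract}

\maketitle

\section{Introduction and statement of results}

Call a product of exactly $k$ distinct primes an $E_k$ number. By a theorem of Landau, these numbers have density $\asymp(\log\log X)^{k-1}/\log X$ near $X$. If they behave like a random set, a typical progression should contain one as soon as it is expected to contain many.

\begin{conjecture}\label{conj}
Fix $k\ge 1$. Let $X$ be large, $0<L\le X$ and $q\ge1$, and put
\begin{equation}\label{eq:A}
A=\frac{L(\log\log X)^{k-1}}{\varphi(q)\log X}.
\end{equation}
The proportion of $(a,x)\in(\ZZ/q\ZZ)^\times\times[X,2X]$ for which $(x,x+L]$ contains no $E_k$ number $n\equiv a\ (q)$ tends to $0$ as $A\to\infty$.
\end{conjecture}

The case $k=1$ is the conjecture with which Pandey~\cite{Pa} begins. For $q=1$, Heath-Brown~\cite{He} derived it from the Riemann hypothesis and a pair correlation hypothesis. The Riemann hypothesis alone gives it with the loss of a factor $\log X$, by work of Selberg~\cite{Se}.

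Sieve methods reach the scale $\varphi(q)\log X$ if the number of prime factors is not prescribed. Following Mikawa~\cite{Mi} and Matom\"aki~\cite{Ma}, Pandey~\cite{Pa} showed that almost all progressions contain a number with \emph{at most} two prime factors once $L/(\varphi(q)\log X)\to\infty$. The parity problem prevents such arguments from producing $E_k$ numbers for any given $k$.

The strongest results on $E_k$ numbers use the method of Matom\"aki and Radziwi\l\l~\cite{MR}, and concern $q=1$. Ter\"av\"ainen proved the following, in which $\log_j$ is the $j$-fold iterated logarithm.

\begin{theorem}[{\cite[Theorems 1 and 2]{Te}}]
Almost all intervals $[x,x+(\log\log x)^{6+\varepsilon}\log x]$ contain an $E_3$ number. For $k\ge4$ and some $C_k>0$, almost all intervals $[x,x+(\log_{k-1}x)^{C_k}\log x]$ contain an $E_k$ number.
\end{theorem}

For $k=2$, Matom\"aki and Ter\"av\"ainen~\cite{MT} obtained the length $(\log x)^{2.1}$. Goudout~\cite{Go} reached the optimal length for integers with $k\asymp\log\log x$ prime factors, and came within a power of $\log\log x$ of it for fixed $k\ge5$. To our knowledge, Conjecture~\ref{conj} was not known for any fixed $k$, even with $q=1$. We prove it for every $k\ge3$.

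\begin{theorem}\label{thm:main}
Fix $k\ge3$, and let $c>0$ be small enough in terms of $k$. Let $X$ be large, $0<L\le X$ and $q\ge1$, and suppose that the quantity \eqref{eq:A} satisfies
\[
1\le A\le(\log X)^{1/1000}.
\]
Then the set of $(a,x)\in(\ZZ/q\ZZ)^\times\times[X,2X]$ for which
\[
\#\{x<n\le x+L:\ n\equiv a\ (q),\ n\text{ is an $E_k$ number}\}\le cA
\]
has measure $\ll_k\varphi(q)X/A$.
\end{theorem}

Conjecture~\ref{conj} for larger $A$ follows by shortening the interval. We record the two extreme cases. Let $k\ge3$, and let $\psi$ tend to infinity arbitrarily slowly. Taking $q=1$, almost all intervals
\[
\Big(x,\ x+\psi(x)\frac{\log x}{(\log\log x)^{k-1}}\Big]
\]
contain an $E_k$ number. Taking $L=X$, almost all reduced classes to any large modulus $q$ contain an $E_k$ number
\[
n\le\psi(q)\frac{\varphi(q)\log q}{(\log\log q)^{k-1}}.
\]

By Landau's theorem, the count in Theorem~\ref{thm:main} has mean $O(A)$. So the lower bound $cA$ has the right order, and when $A\to0$ almost all progressions contain no $E_k$ number. The range in the theorem is therefore optimal.

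For $q>1$ we use, in Lemma~\ref{lem:qrh} and nowhere else, the theorem of the preprint~\cite{OA1} that Dirichlet $L$-functions have no zeros with real part greater than $7/8$. For $q=1$ we give a substitute based on the Vinogradov--Korobov region. Thus the result on short intervals is independent of~\cite{OA1}.

We count numbers $pp'm$, where $p$ and $p'$ are primes of size $\exp((\log X)^\alpha)$ with small $\alpha>0$. These form a positive proportion of all $E_k$ numbers. The mean value theorem for Dirichlet polynomials is useless for them, since it loses a factor of about the size of the smallest prime. We replace it by a large sieve inequality for the averages of a function $g(mpp')$ over $p$ and $p'$, as $m$ runs over a sifted set. This is proved in two steps. In \S\ref{sec:typeII} we compare the sum over all integers $m$ with an integral, saving a small power of $\log X$. In \S\ref{sec:sifted} we pass from all $m$ to sifted $m$, losing only a constant. For this we view the sieve as a random deletion of edges from a hypergraph, and estimate a non-backtracking operator by the trace method.

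Several of the devices come from work on Chowla's conjecture. Dilation by small primes was used to turn correlations into problems on graphs in~\cite{MRT1,Ta}, and the spectral study of these graphs is due to Helfgott and Radziwi\l\l~\cite{HR}. Pilatte~\cite{Pi} brought in products of several primes and non-backtracking operators. Graphs whose vertices carry lists of small prime divisors, only a few of which change at each step, appear in~\cite{OA2}; see also~\cite{Wa}. The change of variables in \S\ref{sec:typeII} is in the spirit of~\cite{MRT2}, and our count of walks is in that of F\"uredi and Koml\'os~\cite{FK}. What is new is the separation into the two steps above, which lets the sieve supply the cancellation in the trace. No theorem from these papers is needed.

We remark that the method does not reach $k=2$, and the cases $k=1,2$ of Conjecture~\ref{conj} are left open. The reason is given at the end of \S\ref{sec:walks}.

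\subsection{Notation and conventions}
From now on $k,X,L,q,A$ are as in Theorem~\ref{thm:main}. Implied constants may depend on $k$, and $X$ is large in terms of $k$. We put $\LL=\log X$, $\eta=1/1000$, and
\begin{gather*}
\delta=\frac{L}{4X},\qquad h=\frac{7L}{q},\qquad J=\lfloor\LL^{100\eta}\rfloor,\qquad \ell=\lfloor\LL^{103\eta}\rfloor,\\
z_0=\exp(\LL^{\eta}),\qquad z=\exp(\LL^{1-104\eta}).
\end{gather*}
The hypotheses give $\varphi(q)\le X$, and hence
\begin{equation}\label{eq:h}
q/\varphi(q)\ll\log\LL,\qquad \LL^{1/2}\le h\le\LL^{1+\eta},\qquad q\le X.
\end{equation}

We write $\|\cdot\|$ for the $L^2$ norm of a function or vector and for the operator norm of a matrix, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. For symmetric matrices, $Y\preceq Y'$ means that $Y'-Y$ is positive semidefinite. The length of an interval $\mc J$ is $|\mc J|$.

\section{Standard lemmas}

We need Brun's pure sieve in a dimension that grows with $X$.

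\begin{lemma}\label{lem:sieve}
Let $\mc T$ be a set of primes in $(\LL,z]$. For $p\in\mc T$, let $\Omega_p$ be a set of at most $2\ell$ classes modulo $p$. Let $d$ have no prime factor in $\mc T$. Then for every $b$ and every interval $\mc J$, the number of $n\in\mc J$ with $n\equiv b\ (d)$ and $n\bmod p\notin\Omega_p$ for all $p\in\mc T$ is
\[
\frac{|\mc J|}{d}\prod_{p\in\mc T}\Big(1-\frac{|\Omega_p|}{p}\Big)\Big(1+O\big(\exp(-\LL^{104\eta}/8)\big)\Big)+O(X^{1/2}).
\]
\end{lemma}

\begin{proof}
Let $s=\lfloor\LL^{104\eta}/4\rfloor$. The count lies between the truncations of inclusion--exclusion at orders $s-1$ and $s$. These involve moduli $e\le z^s\le X^{1/4}$, each with remainder $O(\prod_{p\mid e}|\Omega_p|)=O(e)$. So the total remainder is $O(X^{1/2})$.

Put $\kappa=\sum_p|\Omega_p|/p\le2\ell\log\LL=o(s)$. The two truncated densities lie on either side of the full product and differ by at most $\kappa^s/s!\le\exp(-s)$. The product is at least $\exp(-2\kappa)\ge\exp(-s/2)$, and the lemma follows.
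\end{proof}

The next lemma is a case of the matrix Chernoff bound~\cite[Theorem 1.1]{Tr}.

\begin{lemma}\label{lem:chernoff}
Let $Y_1,\dots,Y_n$ be independent random positive semidefinite $d\times d$ matrices with $\|Y_i\|\le R$ for all $i$ and $\|\sum_i\EE Y_i\|\le R$. For $u\ge8$, the probability that $\|\sum_iY_i\|\ge uR$ is at most $de^{-u}$.
\end{lemma}

\subsection{Sums over primes}

\begin{lemma}\label{lem:qrh}
For a character $\chi$ modulo $q$, real $t$ and $Y\ge2$,
\[
\sum_{n\le Y}\Lambda(n)\chi(n)n^{it}\ll\one_{\chi=\chi_0}\frac{Y}{1+|t|}+Y^{9/10}\log^2\big(qY(|t|+2)\big).
\]
\end{lemma}

\begin{proof}
By~\cite{OA1}, $L(s,\chi)\ne0$ for $\Re s>7/8$. The partial fraction expansion then gives $\frac{L'}{L}(s,\chi)\ll\log(q(|\Im s|+2))$ for $\Re s\ge9/10$ and $|s-1|\ge1/20$. Apply Perron's formula with height $\asymp Y$, and move the contour to real part $9/10$.
\end{proof}

When $q=1$ we use the following instead.

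\begin{lemma}\label{lem:sparse}
There is an absolute constant $B\ge100$ with the following property. Let $\mc W\subset\{t:\LL^B\le|t|\le X^3\}$ have measure at most $X^{o(1)}$. Let $X^{9/10}\le M\le X$, and let $\mc J\subset[M,100M]$ be an interval. Then
\[
\int_{\mc W}\Big|\sum_{p\in\mc J}p^{it}\Big|^2dt\ll M^2\LL^{-30}.
\]
\end{lemma}

\begin{proof}
By partial summation, and since higher prime powers are negligible, it is enough to treat $S(t)=\sum_{n\in\mc J}\Lambda(n)n^{it}$. The Vinogradov--Korobov zero-free region gives $S(t)\ll M\LL^{-B}$ on $\mc W$. So it suffices to show that
\begin{equation}\label{eq:L1}
\int_{\mc W}|S(t)|\,dt\ll M\LL^{C}
\end{equation}
with $C$ independent of $B$.

For $N\ge X^{1/4}$ and $|t|\le2X^3$, van der Corput's estimates~\cite[Chapter 8]{IK} give
\begin{equation}\label{eq:vdc}
\sum_{N<n\le N'}n^{it}\ll\frac{N}{1+|t|}+N^{1-c_0}\qquad(N'\le2N)
\end{equation}
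with an absolute $c_0>0$. By duality and Schur's test, it follows that
\begin{equation}\label{eq:halasz}
\int_{\mc W}\Big|\sum_{N<n\le2N}a_nn^{it}\Big|^2dt\ll N\LL\sum_n|a_n|^2
\end{equation}
for all complex $a_n$.

Apply Vaughan's identity with both parameters equal to $M^{1/3}$. In the Type I sums the smooth variable is at least $M^{1/3}$, and \eqref{eq:L1} follows from \eqref{eq:vdc}. In the Type II sums both variables exceed $M^{1/3}$. Split them dyadically and separate them by Perron's formula, at the cost of a power of $\LL$. Then \eqref{eq:L1} follows from Cauchy--Schwarz and \eqref{eq:halasz}.
\end{proof}

\section{Setup}

\subsection{The numbers to be counted}
Let $b_j=\lfloor\LL^{j\eta/k}\rfloor$, and define sets of primes
\[
\mc P_j=\{p\nmid q:2^{b_j}<p\le2^{b_{j+1}}\}\quad(1\le j<k),\qquad \mc R=\{r\nmid q:z_0<r\le z\}.
\]
These sets are disjoint, and their elements exceed any fixed power of $\LL$. As $q$ has $O(\LL)$ prime factors, Mertens' estimates give $\sum_{p\in\mc P_j}1/p\asymp\log\LL$ and
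\begin{equation}\label{eq:rho}
\rho:=\prod_{r\in\mc R}\Big(1-\frac1r\Big)\ll\LL^{105\eta-1},\qquad\text{so that}\qquad\rho h\ll\LL^{106\eta}.
\end{equation}

Split $\mc P=\mc P_1\cup\mc P_2$ into the \emph{blocks} $\mc B_i=\mc P\cap(2^i,2^{i+1}]$, where $b_1\le i<b_3$. There are at most $\LL^\eta$ blocks, and $K_i:=|\mc B_i|\asymp2^i/i$. A sum over $(i,j)$ will always be over $b_1\le i<b_2\le j<b_3$.

Let $\mc M_{ij}$ be the set of products
\[
m=p_3\cdots p_k\in[2^{-i-j-3}X,\ 3\cdot2^{-i-j}X]
\]
in which $p_s\in\mc P_s$ for $3\le s<k$, and $p_k>z$ is a prime not dividing $q$. No such $m$ has a prime factor in $\mc P\cup\mc R$. Let $\mc N$ be the set of all $pp'm$ with $p\in\mc B_i$, $p'\in\mc B_j$ and $m\in\mc M_{ij}$ for some $(i,j)$. Each element of $\mc N$ is an $E_k$ number in $[X/8,12X]$ and has just one such representation.

For products in $[X/2,3X]$, the size condition on $m$ is automatic. Put $\sigma=\LL^{-2B}$, with $B$ from Lemma~\ref{lem:sparse}. The prime number theorem, applied to $p_k$, gives
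\begin{equation}\label{eq:count}
|\mc N|\ll\frac{X(\log\LL)^{k-1}}{\LL},\qquad
\big|\mc N\cap[xe^{-\sigma},xe^\sigma]\big|\gg\frac{\sigma X(\log\LL)^{k-1}}{\LL}
\end{equation}
for $X\le x\le2e^{1/4}X$.

\subsection{Reduction to two estimates}
We work on the group $\GG=\RR_{>0}\times(\ZZ/q\ZZ)^\times$. Its Haar measure is the product of $dx/x$ and counting measure. A positive integer $d$ coprime to $q$ is identified with $(d,d\bmod q)\in\GG$. For $y=(x,a)\in\GG$, let
\[
I(y)=\{n:x<n\le xe^\delta,\ n\equiv a\ (q)\},\qquad\mu(y)=\frac{(e^\delta-1)x}{q}\le\frac{hx}{14X}.
\]
Then $|I(y)|$ differs from $\mu(y)$ by at most $1$. We have $m\in I(y/d)$ if and only if $md\in I(y)$. For $(n,q)=1$, the set of $y$ with $n\in I(y)$ has measure $\delta$.

Define averaging operators on $L^2(\GG)$ by
\[
\sT_if(y)=\frac1{K_i}\sum_{p\in\mc B_i}f(yp),\qquad
\sM f(x,a)=\frac1{2\sigma\varphi(q)}\sum_{b\in(\ZZ/q\ZZ)^\times}\int_{-\sigma}^\sigma f(xe^v,b)\,dv.
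\]
Let $F(y)=|I(y)\cap\mc N|$. If $x\in[X,2X]$, then $xe^\delta\le x+L$, so $F(x,a)$ is at most the count in Theorem~\ref{thm:main}. For such $x$, \eqref{eq:count} gives
\[
\sM F(x,a)=\frac1{2\sigma\varphi(q)}\int_0^\delta\big|\mc N\cap[xe^{s-\sigma},xe^{s+\sigma}]\big|\,ds\gg A.
\]
By Chebyshev's inequality, Theorem~\ref{thm:main} follows from
\begin{equation}\label{eq:var}
V:=\|F-\sM F\|^2\ll A\varphi(q).
\end{equation}

Let $g=(\Id-\sM)^2F$. Since $\sM$ is a self-adjoint contraction, $V=\langle F,g\rangle$ and $\|g\|^2\le4V$. Also $0\le F\le h$, so
\begin{equation}\label{eq:g}
g\text{ is real},\qquad|g|\le4h,\qquad g(x,a)=0\text{ unless }X/12\le x\le13X.
\end{equation}
Substituting $y=upp'$, we find that
\[
V=\sum_{(i,j)}K_iK_j\int_\GG|I(u)\cap\mc M_{ij}|\ \sT_i\sT_jg(u)\,du.
\]
With $\sT_i\sT_jg$ replaced by $1$, the right side would be $\delta|\mc N|\ll A\varphi(q)$. So Cauchy--Schwarz gives $V^2\ll A\varphi(q)\mc S$, where
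\[
\mc S=\sum_{(i,j)}K_iK_j\int_\GG|I(u)\cap\mc M_{ij}|\,\big(\sT_i\sT_jg(u)\big)^2du.
\]
We shall prove that
\begin{equation}\label{eq:freq}
\max_i\|\sT_ig\|^2\ll\LL^{-2}\|g\|^2+q\LL^{-10},
\end{equation}
\begin{equation}\label{eq:large}
\mc S\ll\|g\|^2+\LL^{1/5}\max_i\|\sT_ig\|^2+q\LL^{-80}.
\end{equation}
Together these give $V^2\ll A\varphi(q)(V+\varphi(q))$, which implies \eqref{eq:var}.

The estimate \eqref{eq:freq} is the easier one, and we prove it now. Write
\[
\hat g(t,\chi)=\sum_a\int_0^\infty g(x,a)\chi(a)x^{it}\frac{dx}x,\qquad
\theta(t,\chi)=\frac1{|\mc B|}\sum_{p\in\mc B}\chi(p)p^{it},
\]
where $\mc B$ is the block under consideration, and let $\sT$ be its averaging operator. By Plancherel,
\[
\|\sT g\|^2=\frac1{2\pi\varphi(q)}\sum_{\chi}\int_\RR|\theta(t,\chi)|^2|\hat g(t,\chi)|^2dt,
\]
and
\[
|\hat g(t,\chi)|\le\Big|1-\one_{\chi=\chi_0}\frac{\sin\sigma t}{\sigma t}\Big|^2\min\Big(\delta,\frac2{|t|}\Big)\Big|\sum_{n\in\mc N}\chi(n)n^{it}\Big|.
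\]
The range $|t|>X^3$ contributes $O(1/X)$. The range $\chi=\chi_0$, $|t|\le\LL^B$ contributes $\ll\LL^{-7B}(\delta X)^2/\varphi(q)\ll q\LL^{-10}$, since $\delta X\ll qh$. The pairs with $|\theta(t,\chi)|\le\LL^{-1}$ contribute at most $\LL^{-2}\|g\|^2$. By Lemma~\ref{lem:qrh} and partial summation, there are no other pairs. This proves \eqref{eq:freq}.

For $q=1$ we can avoid Lemma~\ref{lem:qrh}. Let $\mc W$ be the set of $t$ with $\LL^B\le|t|\le X^3$ and $|\theta(t,1)|>\LL^{-1}$. Say $\mc B\subset(P,2P]$, and put $K=|\mc B|$ and $s=\lceil3\LL/\log P\rceil\ll\LL^{1-\eta/k}$. The mean value theorem for the Dirichlet polynomial $\theta^s$ shows that $\mc W$ has measure
\[
\ll\LL^{2s}(2P)^ss!\,K^{-s}=\exp(O(s\log\LL))=X^{o(1)}.
\]
Once $d=p_1\cdots p_{k-1}$ is fixed, the largest prime factor of an element of $\mc N$ runs over the primes of an interval in $[X/(8d),12X/d]$. By Lemma~\ref{lem:sparse} and the triangle inequality in $L^2(\mc W)$, the contribution of $\mc W$ is
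\[
\ll(\delta X)^2(\log\LL)^{2k}\LL^{-30}\ll\LL^{-10},
\]
as required.

The next two sections prove \eqref{eq:large}. They use nothing about $g$ except \eqref{eq:g}.

\section{Type II sums on average}\label{sec:typeII}

In this section we estimate an analogue of $\mc S$ with one small prime, in which $m$ runs over all integers.

\begin{proposition}\label{prop:typeII}
For every block $\mc B_i$,
\[
K_i\int_\GG|I(u)|\,\big(\sT_ig(u)\big)^2du\ll h\|\sT_ig\|^2+h\LL^{-1/5}\|g\|^2+q\LL^{-90}.
\]
\end{proposition}

Here and in \S\ref{sec:sifted}, we attach a matrix to each progression $I(y)$ and bound it outside a small family of progressions. Write
\[
\mc A(n_*,N)=\{n_*+qt:0\le t<N\}\qquad(n_*\ge1,\ 1\le N\le e^\ell).
\]
Call a family $\mc F$ of such progressions \emph{rare} if, for every $N$ and every interval $\mc J$,
\[
\#\{n_*\in\mc J:\mc A(n_*,N)\in\mc F\}\le\LL^{-100}|\mc J|+X^{3/4}.
\]
By the \emph{random model} we mean that $N$ is fixed and $n_*$ is uniformly distributed modulo the product of the primes in $\mc P\cup\mc R$. Its residues modulo these primes are then independent. In the model, terms of the progression are identified with their indices $t$.

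\begin{lemma}\label{lem:rare}
If $\mc F$ is rare, the set of $y=(x,a)\in\GG$ with $X/12\le x\le X^{3/2}$ and $I(y)\in\mc F$ has measure $\ll q\LL^{-99}$.
\end{lemma}

\begin{proof}
Restrict to $Y\le x<2Y$. The first term of $I(y)$ is $n_*=x+v$ with $0<v\le q$, and $(n_*,v)$ determines $y$. For fixed $v$, the number of terms is $1+\lfloor((n_*-v)e^\delta-n_*)/q\rfloor$. This is monotone in $n_*$, so each value is taken on an interval. Hence, for each $v$, at most $\LL^{-100}Y+e^\ell X^{3/4}\ll\LL^{-100}Y$ values of $n_*$ give a member of $\mc F$. Integrate over $v$, using $dx/x\le dv/Y$, and sum over $O(\LL)$ values of $Y$.
\end{proof}

Fix a block $\mc B=\mc B_i$, and write $P=2^i$ and $K=K_i\le P$. For $\mc A=\mc A(n_*,N)$ with $N\le2hP$, and $p\in\mc B$, let
\[
w_p=\big(\one_{p\mid n}-1/p\big)_{n\in\mc A}\in\RR^N.
\]
Let $\Gamma$ be the $K\times K$ matrix with zero diagonal and off-diagonal entries $\langle w_p,w_{p'}\rangle$. For $p\ne p'$,
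\begin{equation}\label{eq:gram}
\langle w_p,w_{p'}\rangle=\#\{n\in\mc A:pp'\mid n\}-\frac N{pp'}+O\Big(\frac1P\Big).
\end{equation}
In particular the entries of $\Gamma$ are $O(1)$, because $N\le P^2$.

\begin{lemma}\label{lem:gamma}
The progressions with $N\le2hP$ and $\|\Gamma\|>h^{1/2}\LL^{4\eta}$ form a rare family.
\end{lemma}

\begin{proof}
Let $s=\lceil\LL^\eta\rceil$ and $u=\lceil\LL^{3\eta}\rceil$. We first work in the random model, where the vectors $w_p$ are independent. For $\alpha\in\RR^N$, the large sieve inequality gives
\begin{equation}\label{eq:cov}
\sum_{p\in\mc B}\EE\langle w_p,\alpha\rangle^2
=\sum_{p\in\mc B}\frac1{p^2}\sum_{b=1}^{p-1}\Big|\sum_{t}\alpha_te^{2\pi ibt/p}\Big|^2
\le\frac{N+4P^2}{P^2}\|\alpha\|^2\le5\|\alpha\|^2.
\end{equation}

For $S\subset\mc B$, let $\Gamma_S$ be obtained from $\Gamma$ by setting to zero all entries outside $S\times(\mc B\setminus S)$. The probability that some term of $\mc A$ has at least $u$ prime factors in $S$ is at most $N/u!\le Ne^{-u}$. Condition on the residues of $n_*$ modulo the primes of $S$, and suppose that this event does not occur.

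Each $p'\in\mc B$ divides $O(h)$ terms of $\mc A$. So \eqref{eq:gram} and the bound $\|w_{p'}\|^2\ll h$ give
\[
\sum_{p\in S}|\langle w_p,w_{p'}\rangle|\ll hu\qquad(p'\in\mc B).
\]
Let $W_S$ be the matrix with columns $w_p$, $p\in S$. By Schur's test, $\|W_S\|^2\ll hu$. The columns $\gamma_{p'}=W_S^{\top}w_{p'}$ of $\Gamma_S$, for $p'\notin S$, are independent. They have bounded entries, so $\|\gamma_{p'}\|^2\ll hu$. By \eqref{eq:cov},
\[
\Big\|\sum_{p'\notin S}\EE\,\gamma_{p'}\gamma_{p'}^\top\Big\|\le5\|W_S\|^2\ll hu.
\]
Lemma~\ref{lem:chernoff} now shows that $\|\Gamma_S\|^2\ll hu^2$ outside an event of total probability at most $(N+K)e^{-u}$.

Always $\|\Gamma_S\|\ll P$, and $s\log P=o(u)$. Hence $(\EE\|\Gamma_S\|^{2s})^{1/2s}\ll h^{1/2}u$. The same bound holds for $\Gamma$, which is $4$ times the average of $\Gamma_S$ over all $S\subset\mc B$. Since $K\le e^s$, we get
\[
\EE\tr\Gamma^{2s}\le(Ch^{1/2}u)^{2s}
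\]
with $C$ absolute.

Finally, $\tr\Gamma^{2s}$ is a sum of $K^{2s}$ terms of size $e^{O(s)}$, each periodic in $n_*$ with period at most $(2P)^{2s}$. Therefore
\[
\sum_{n_*\in\mc J}\tr\Gamma^{2s}\le(Ch^{1/2}u)^{2s}|\mc J|+\exp(O(\LL^{2\eta})).
\]
The lemma follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:typeII}]
On the support of $\sT_ig$ we have $K\mu(u)\le h$. So replacing $|I(u)|$ by $\mu(u)$ gives at most $h\|\sT_ig\|^2$. It remains to bound from above
\[
\frac1K\sum_{p,p'\in\mc B}\int_\GG\big(|I(u)|-\mu(u)\big)g(up)g(up')\,du.
\]
An integer below $X^2$ has at most $\LL$ prime factors in $\mc P$. Thus the terms with $p=p'$ contribute at most
\[
\frac1K\int_\GG g(y)^2\sum_{n\in I(y)}\#\{p\in\mc B:p\mid n\}\,dy\le\frac{h\LL}K\|g\|^2\le\|g\|^2.
\]
In the other terms substitute $y=upp'$. They become
\begin{equation}\label{eq:offdiag}
\frac1K\int_\GG\sum_{p\ne p'}g(y/p)g(y/p')\Big(\#\{n\in I(y):pp'\mid n\}-\frac{\mu(y)}{pp'}\Big)dy.
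\end{equation}
Only $y=(x,a)$ with $XP/12\le x\le26XP$ contribute, and for these $1\le|I(y)|\le2hP$. By \eqref{eq:gram}, the matrix in \eqref{eq:offdiag} differs from the matrix $\Gamma$ of $I(y)$ by $O(1/P)$ in each entry, and so by $O(1)$ in norm.

We have $\int\sum_pg(y/p)^2dy=K\|g\|^2$. So the $y$ for which $I(y)$ is outside the family of Lemma~\ref{lem:gamma} contribute
\[
\ll h^{1/2}\LL^{4\eta}\|g\|^2\ll h\LL^{-1/5}\|g\|^2,
\]
by \eqref{eq:h}. For every $y$, the sum over $p\ne p'$ in \eqref{eq:offdiag} is $\ll h^2\cdot hP\LL^2$. By Lemma~\ref{lem:rare}, the remaining $y$ contribute $\ll h^3(P/K)q\LL^{-97}\ll q\LL^{-90}$.
\end{proof}

\section{Bounding \texorpdfstring{\eqref{eq:large}}{the sifted sum}}\label{sec:sifted}

\subsection{Points and lines}
Let $\mc D$ be the set of squarefree products of primes of $\mc P$ with exactly $J-1$ prime factors in each block. Define $\mc E_{ij}$ in the same way, but with $J$ prime factors in each of $\mc B_i$ and $\mc B_j$. Let $\mc E$ be the union of the disjoint sets $\mc E_{ij}$. Every $E\in\mc E$ has at most $J\LL^\eta\le\ell$ prime factors, and
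\[
E\le\exp(J\LL^{2\eta})\le e^\ell/h.
\]
Comparing binomial coefficients gives
\begin{equation}\label{eq:sizes}
\frac{K_iK_j}2\le\frac{J^2|\mc E_{ij}|}{|\mc D|}=(K_i-J+1)(K_j-J+1)\le K_iK_j.
\end{equation}
Each $E\in\mc E$ has exactly $J^2$ divisors in $\mc D$. Let $v_E\in\RR^{\mc D}$ be $J^{-1}$ times the indicator vector of these divisors. It is a unit vector.

Let $E(n)$ be the product of the primes of $\mc P$ dividing $n$. Let $\zeta(n)$ be $1$ if $n$ has no prime factor in $\mc R$, and $0$ otherwise. Given $\mc A=\mc A(n_*,N)$, call $n\in\mc A$ a \emph{point} if
\[
E(n)\in\mc E,\qquad\text{and}\qquad N\le hD\ \text{ for all }D\in\mc D\text{ dividing }n.
\]
For a point $n$, write $v_n=v_{E(n)}$. The $J^2$ elements of $\mc D$ that divide $n$ are the \emph{lines} through $n$.

The indices $t$ of the points on a line $D$ are congruent modulo $D$, and they lie in a range of length $N\le hD$. Since the primes of $\mc P\cup\mc R$ exceed $h$, this has three consequences.
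\begin{enumerate}
\item[(L1)] A line through a point contains at most $h$ other points.
\item[(L2)] If $p\in\mc P\cup\mc R$ and $p\nmid D$, the points on $D$ are distinct modulo $p$.
\item[(L3)] Two distinct points lie on at most one common line.
\end{enumerate}
To deduce (L3) from (L2), note that if $D'\ne D$ are lines, then $D'$ has a prime factor not dividing $D$.

Call two distinct points \emph{adjacent} if they lie on a common line. By (L3), the Gram matrix of the vectors $v_n$ is $\Id+G$, where $G$ is $J^{-2}$ times the adjacency matrix. By (L1),
\begin{equation}\label{eq:G}
\|G\|\le h.
\end{equation}

The main step in the proof of \eqref{eq:large} is the following.

\begin{proposition}\label{prop:sparsify}
For all progressions $\mc A(n_*,N)$ outside a rare family,
\[
\sum_n\zeta(n)v_nv_n^\top\preceq50\,\Id+2\rho\sum_nv_nv_n^\top,
\]
where both sums are over the points of the progression.
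\end{proposition}

We first show how it applies to $\mc S$. For $y\in\GG$, let $g_y=(g(y/D))_{D\in\mc D}$, so that $\int\|g_y\|^2dy=|\mc D|\,\|g\|^2$. For $E\in\mc E_{ij}$, put
\[
\bar g_E(u)=\frac1{J^2}\sum_{\substack{p\in\mc B_i,\ p'\in\mc B_j\\pp'\mid E}}g(upp')=\frac1J\langle g_{uE},v_E\rangle.
\]
The average of $\bar g_E(u)$ over $E\in\mc E_{ij}$ is $\sT_i\sT_jg(u)$. Apply Cauchy--Schwarz to this average, substitute $y=uE$, and use \eqref{eq:sizes}. This gives
\[
\mc S\le\frac2{|\mc D|}\int_\GG\sum_{(i,j)}\ \sum_{E\in\mc E_{ij}}\ \sum_{\substack{m\in\mc M_{ij}\\mE\in I(y)}}\langle g_y,v_E\rangle^2\,dy.
\]

Consider a term on the right, with $y=(x,a)$ and $n=mE$. Then $E(n)=E$ and $\zeta(n)=1$, so different terms give different $n$. If $D\in\mc D$ divides $n$, then $n/D\in\mc N$. Hence $x<12XD$, and so $|I(y)|\le hD\le e^\ell$. Thus $n$ is a point of $I(y)$, and $X/12\le x\le X^{3/2}$.

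The integrand is therefore at most $\sum_n\zeta(n)\langle g_y,v_n\rangle^2$, summed over the points of $I(y)$. By \eqref{eq:G} and \eqref{eq:g}, this is always $\ll h^3|\mc D|$. We use this bound and Lemma~\ref{lem:rare} on the rare family, and Proposition~\ref{prop:sparsify} elsewhere. In the last sum of the proposition we then allow all pairs $n\in I(y)$, $E\in\mc E$ with $E\mid n$, and undo the substitution. By \eqref{eq:sizes}, we obtain
\begin{equation}\label{eq:SS'}
\mc S\ll\|g\|^2+\rho\,\mc S'+q\LL^{-90},
\end{equation}
where
\[
\mc S'=\sum_{(i,j)}K_iK_j\int_\GG|I(u)|\ \frac1{|\mc E_{ij}|}\sum_{E\in\mc E_{ij}}\bar g_E(u)^2\,du.
\]
The sum $\mc S'$ is estimated in \S\ref{sec:collect}. The next three subsections prove Proposition~\ref{prop:sparsify}.

\subsection{Moments of the sieve}
Put $\xi(n)=\zeta(n)-\rho$. In the random model these variables have mean zero. They are not independent, but a variable that occurs only once in a product still produces cancellation.

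\begin{lemma}\label{lem:moments}
Let $n_1,\dots,n_d$ be terms of the progression with fixed distinct indices, where $d\le2\ell$. Let $e_1,\dots,e_d\ge1$ be integers. Let $S\subset\{1,\dots,d\}$ be such that $e_s=1$ for $s\in S$, and such that no three of the $n_s$ with $s\in S$ are congruent modulo the same $r\in\mc R$. Then, in the random model,
\[
\Big|\EE\prod_{s=1}^d\xi(n_s)^{e_s}\Big|\le2^{d+1}\rho^d\LL^{-|S|}.
\]
\end{lemma}

\begin{proof}
Each $r\in\mc R$ partitions $\{1,\dots,d\}$ into classes, according to the residue of $n_s$ modulo $r$. This partition does not depend on $n_*$. For $\alpha\in\mathbb C^d$, define
\begin{align*}
\omega_r(\alpha)&=\sum_{\text{classes }\mc C}\Big(1-\prod_{s\in\mc C}(1-\alpha_s)\Big),\\
\Phi(\alpha)&=\prod_{r\in\mc R}\Big(1-\frac{\omega_r(\alpha)}r\Big)\Big(1-\frac1r\Big)^{-(\alpha_1+\dots+\alpha_d)}.
\end{align*}
Then $\Phi$ is entire. For $U\subset\{1,\dots,d\}$, the value $\omega_r(\one_U)$ is the number of classes meeting $U$. Hence $\EE\prod_{s\in U}\zeta(n_s)=\rho^{|U|}\Phi(\one_U)$.

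For $s\notin S$, write $\xi(n_s)^{e_s}=(-\rho)^{e_s}+\beta_s\zeta(n_s)$, where $|\beta_s|\le1$. Expanding the product, we get
\begin{equation}\label{eq:diff}
\Big|\EE\prod_s\xi(n_s)^{e_s}\Big|\le\rho^d\sum_{U\cap S=\emptyset}\Big|\sum_{U'\subset S}(-1)^{|S\setminus U'|}\Phi(\one_{U\cup U'})\Big|.
\end{equation}

Fix $U$. Set $\alpha_s=\one_U(s)$ for $s\notin S$, and let $|\alpha_s|\le\LL+1$ for $s\in S$. If all classes for $r$ are singletons, then $\omega_r(\alpha)=\sum_s\alpha_s$, and the factor of $\Phi$ at $r$ is $1+O(\LL^4/r^2)$. Any other $r$ divides the difference of two of the indices. Since $N\le e^\ell$, there are at most $2\ell^3$ such $r$. As each class contains at most two elements of $S$, their factors are $1+O(\LL^3/r)$. Since all $r$ exceed $z_0$, it follows that $|\Phi(\alpha)|\le2$.

The inner sum in \eqref{eq:diff} is the integral over $[0,1]^S$ of the mixed derivative of $\Phi$, taken once in each variable $\alpha_s$ with $s\in S$. By Cauchy's estimate on discs of radius $\LL$, it is at most $2\LL^{-|S|}$ in absolute value. Summing over $U$ proves the lemma.
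\end{proof}

\subsection{Counting walks}\label{sec:walks}
Let $\Xi$ be the diagonal matrix with entries $\xi(n)$, indexed by the points, and put $Q=(\Xi G)^\ell\,\Xi$. Then
\begin{equation}\label{eq:trace}
\|Q\|_{\HS}^2=J^{-4\ell}\sum_{n_0,\dots,n_{2\ell-1}}\xi(n_0)\xi(n_\ell)\prod_{s=0}^{2\ell-1}\xi(n_s),
\end{equation}
where the sum is over closed walks: $n_s$ is adjacent to $n_{s+1}$ for every $s$, with $n_{2\ell}=n_0$.

\begin{lemma}\label{lem:walks}
In the random model, $\EE\|Q\|_{\HS}^2\le300^\ell$.
\end{lemma}

\begin{proof}
Condition on the residues of $n_*$ modulo the primes of $\mc P$. This fixes the points and lines, and does not affect the distribution of $\xi$.

Consider a closed walk, and let $\vis(n)$ be the number of $0\le s<2\ell$ with $n_s=n$. We examine the steps $n_{s-1}\to n_s$ for $1\le s<2\ell$. At such a step, the points $n_0,\dots,n_{s-1}$ are \emph{old}, and the step is \emph{fresh} if $n_s$ is not old. A fresh step is
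\begin{itemize}
\item \emph{regular} if $n_s$ is adjacent to no old point other than $n_{s-1}$;
\item \emph{degenerate} if, for some $r\in\mc R$, the point $n_s$ is congruent modulo $r$ to two distinct old points.
\end{itemize}

Apply Lemma~\ref{lem:moments} to the distinct points of the walk. Take for $S$ those points, other than $n_0$ and $n_\ell$, that are visited once and are reached by a non-degenerate step. No three of them are congruent modulo the same $r$, for the last of the three would be reached by a degenerate step. So the expectation of the term in \eqref{eq:trace} is, in absolute value, at most $2^{2\ell+1}$ times a product of weights, one for each step. The weight is $\rho J^{-2}\LL^{-1}$ for a step into $S$, it is $\rho J^{-2}$ for any other fresh step, and it is $J^{-2}$ for a step that is not fresh.

We give each step one of five labels. For each label we bound the sum of the weights over all possible $n_s$, given $n_0,\dots,n_{s-1}$. We use \eqref{eq:rho} and the sizes $J\asymp\LL^{0.1}$ and $\ell\asymp\LL^{0.103}$. By (L1), a point has at most $J^2h$ neighbours.

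\smallskip
(a) \emph{A fresh step to a point $n\ne n_\ell$ with $\vis(n)=1$.} There are at most $2\ell^2$ pairs of old points, and each pair is congruent modulo at most $\ell$ primes $r\in\mc R$. By (L2), each line through $n_{s-1}$ offers at most $2\ell^3$ degenerate steps. The total weight is at most
\[
\rho h\LL^{-1}+2\ell^3\rho\le J^{-1}.
\]

(b) \emph{Any other fresh step that is regular.} The total weight is at most $\rho h\le J^{1.07}$.

(c) \emph{Any other fresh step.} Suppose the step is along the line $D$. Then $n_s$ shares a line $D'$ with an old point $n'\ne n_{s-1}$. If $D'=D$, then by (L3) there are at most $2\ell$ choices of $D$, and so at most $2\ell h$ choices of $n_s$. If $D'\ne D$, then $n_s$ is divisible by a prime factor of $E(n')$ that does not divide $D$. The old points supply at most $2\ell^2$ such primes. By (L2), this leaves at most $2\ell^2$ choices of $n_s$ for each $D$. The total weight is at most
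\[
2\ell\rho hJ^{-2}+2\ell^2\rho\le J^{0.1}.
\]

(d) \emph{A step along an edge already traversed (in either direction), from a point visited at most twice so far.} There are at most $3$ choices. The total weight is at most $3J^{-2}\le J^{-1.9}$.

(e) \emph{Any other step that is not fresh.} The total weight is at most $2\ell J^{-2}\le J^{-0.96}$.
\smallskip

Sum over $n_{2\ell-1},\dots,n_1$ in turn. The walks with a given start and a given sequence of labels then have total weight at most the product of the corresponding bounds. We claim that this product is at most $J^4$ whenever the sequence of labels belongs to some walk.

Fix such a walk, and assign to each point the product of the bounds for the steps that arrive at it. Call a point \emph{ordinary} if it is not $n_0$ or $n_\ell$, is visited exactly twice, and is first reached by a regular step. Call the other points of the walk \emph{exceptional}, and let $Z$ be the total number of visits to them.

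Let $n\ne n_0,n_\ell$ be exceptional. Its product is $J^{-1}$ if $\vis(n)=1$. It is at most $J^{0.1-0.96}$ if $\vis(n)=2$, and at most $J^{1.07-0.96(\vis(n)-1)}$ if $\vis(n)\ge3$. In each case it is at most $J^{-\vis(n)/4}$. For $n\in\{n_0,n_\ell\}$, the product is at most $J^{1.07-0.96(\vis(n)-1)}\le J^{2-\vis(n)/4}$. So the exceptional points together contribute at most $J^{4-Z/4}$.

Now let $n$ be ordinary, and suppose that the second visit to $n$ comes from $n'$. If $n'$ is also ordinary, this step has label (d). Indeed, whichever of $n$ and $n'$ first appeared later is adjacent to the other. By regularity it was first reached from the other, so the edge between them has already been traversed. In this case the product for $n$ is $J^{1.07-1.9}\le1$. If $n'$ is exceptional, the product for $n$ is at most $J^{1.07-0.96}=J^{0.11}$. At most $Z$ steps leave exceptional points, so this case occurs for at most $Z$ points $n$.

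The full product is thus at most $J^{4-Z/4+0.11Z}\le J^4$, as claimed. There are at most $e^\ell$ starting points and $5^{2\ell}$ sequences of labels. Hence
\[
\EE\|Q\|_{\HS}^2\le e^\ell\,5^{2\ell}\,2^{2\ell+1}J^4\le300^\ell.\qedhere
\]
\end{proof}

This is where $k\ge3$ is needed. The cost $\rho h$ of a fresh step is recovered, when the step is retraced, from the number $J^2$ of lines through a point. The length $\ell$ of the walk has to exceed $\log N$, which is larger than $J$. Sieving $\ell$ numbers at once in turn limits $z$, and forces $\rho h$ to exceed $J$. With only one small prime factor, a point would lie on just $J$ lines, which is not enough.

\subsection{Proof of Proposition~\ref{prop:sparsify}}
We first pass from the random model to $n_*$ in an interval $\mc J$. Split \eqref{eq:trace} according to the indices $t_s$ of the $n_s$ and the values $E_s=E(n_s)$. These data determine whether we have a closed walk, and there are at most $(e^{2\ell})^{2\ell}$ choices for them. Then expand each factor $\xi=\zeta-\rho$. Each choice of data gives at most $2^{2\ell+2}$ terms. Each term is a coefficient of size at most $1$ times the indicator of an event
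\[
E(n_*+qt_s)=E_s\ \text{ for all }s,\qquad\zeta(n_*+qt_s)=1\ \text{ for all }s\in U,
\]
for some set $U$.

Such an event is either empty or of the form in Lemma~\ref{lem:sieve}, with $d$ the least common multiple of the $E_s$. The main term in that lemma is $|\mc J|$ times the probability of the event in the random model. So the main terms add up to $|\mc J|\,\EE\|Q\|_{\HS}^2$.

There are never more than $e^\ell(J^2h)^{2\ell}$ closed walks. Hence the relative errors contribute
\[
\ll|\mc J|\,2^{2\ell}e^\ell h^{2\ell}\exp(-\LL^{104\eta}/8)=o(|\mc J|).
\]
The other errors contribute $\exp(O(\ell^2))X^{1/2}\le X^{3/4}$. By Lemma~\ref{lem:walks},
\[
\sum_{n_*\in\mc J}\|Q\|_{\HS}^2\le2\cdot300^\ell|\mc J|+X^{3/4}.
\]
Thus the progressions with $\|Q\|_{\HS}>30^\ell$ form a rare family.

Take any other progression. Since $(\Xi G)^{\ell+1}=QG$, the bound \eqref{eq:G} shows that every eigenvalue of $\Xi G$ has modulus at most $(30^\ell h)^{1/(\ell+1)}<40$.

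We finish with an identity of Ihara--Bass type. Let $W$ be the matrix with columns $v_n$, so that $W^\top W=\Id+G$. For $0\le\tau\le1/40$, let $\Delta_\tau=\tau\Xi(\Id+\tau\Xi)^{-1}$. Then
\[
\det(\Id-W\Delta_\tau W^\top)=\det\big(\Id-\Delta_\tau(\Id+G)\big)=\frac{\det(\Id-\tau\Xi G)}{\det(\Id+\tau\Xi)}\ne0.
\]
The symmetric matrix $\Id-W\Delta_\tau W^\top$ is the identity at $\tau=0$ and is never singular. By continuity it is positive definite at $\tau=1/40$. In other words,
\[
\sum_n\frac{\xi(n)}{40+\xi(n)}v_nv_n^\top\preceq\Id.
\]
The coefficient is at least $1/50$ when $\zeta(n)=1$, and at least $-\rho/25$ when $\zeta(n)=0$. This proves Proposition~\ref{prop:sparsify}.\qed

\subsection{Collecting bounds}\label{sec:collect}
It remains to estimate $\mc S'$. Suppose a real function $f$ on a finite set is averaged over a uniformly random subset of size $J$. The mean square of the result is at most the square of the mean of $f$, plus $J^{-1}$ times the mean of $f^2$. Apply this to the prime factors of $E$ in $\mc B_j$, and then to those in $\mc B_i$. We get
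\[
\frac1{|\mc E_{ij}|}\sum_{E\in\mc E_{ij}}\bar g_E^{\,2}
\le(\sT_i\sT_jg)^2+\frac{\sT_j[(\sT_ig)^2]+\sT_i[(\sT_jg)^2]}{J}+\frac{\sT_i\sT_j[g^2]}{J^2}.
\]
Moreover, $(\sT_i\sT_jg)^2\le\sT_j[(\sT_ig)^2]$.

Let $\nu(n)$ be the number of primes of $\mc P$ dividing $n$. We move the outer averaging operators onto $|I(u)|$, using $|I(u/d)|=\#\{n\in I(u):d\mid n\}$. This gives
\[
\mc S'\le2\sum_{b_1\le i<b_3}K_i\int_\GG\big(\sT_ig(u)\big)^2\sum_{n\in I(u)}\nu(n)\,du
+\frac1{J^2}\int_\GG g(u)^2\sum_{n\in I(u)}\nu(n)^2\,du.
\]

Let $s=\lceil\LL^\eta\rceil$. The number of $n\le Y$ with $\nu(n)\ge s$ is at most $Y(\log\LL)^s/s!\ll Y\LL^{-100}$. In the $i$-th integral we have $n\ll X/2^i$, and in the last we have $n\ll X$. In all of them $\nu(n)\le\LL$. So by \eqref{eq:g}, the integers with $\nu(n)\ge s$ contribute
\[
\ll h^2\LL^2\cdot\delta X\LL^{-100}\ll q\LL^{-90}.
\]
For the other integers, we apply Proposition~\ref{prop:typeII} to each of the at most $\LL^\eta$ blocks, and use $|I(u)|\le h$ in the last integral. We find that
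\[
\mc S'\ll h\LL^{2\eta}\Big(\max_i\|\sT_ig\|^2+\big(\LL^{-1/5}+J^{-2}\big)\|g\|^2\Big)+q\LL^{-80}.
\]
By \eqref{eq:rho}, $\rho h\LL^{2\eta}\ll\LL^{108\eta}\le\LL^{1/5}\asymp J^2$. Inserting this in \eqref{eq:SS'} gives \eqref{eq:large}. With \eqref{eq:freq}, this proves \eqref{eq:var}, and so Theorem~\ref{thm:main}.\qed

\end{document}
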